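\documentclass[11pt]{article}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\val}{\mathrm{val}}
\newcommand{\cO}{\mathcal{O}}

\title{Hardness of Coloring $2$-Colorable $3$-Uniform Hypergraphs\\
from Ordinary Label Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a short proof that coloring a $2$-colorable $3$-uniform hypergraph on $N$ vertices with $(\log N)^{1/3-o(1)}$ colors is quasi-NP-hard. This simplifies and strengthens the results of Bhangale, Krishna Priya KM, and Rubin-Toles [arXiv, 2026], who obtained the exponent $1/4$ by a randomized reduction and $1/8$ by a deterministic one. Our reduction is deterministic, starts from ordinary bipartite Label Cover, and is analyzed with the Borsuk--Ulam theorem and one greedy choice. The same reduction gives NP-hardness for $(\log N)^{1/3-\varepsilon}$ colors.
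\end{abstract}

\section{Introduction}

A hypergraph is \emph{$3$-uniform} when its hyperedges are sets of three vertices, and \emph{$\chi$-colorable} when its vertices can be given $\chi$ colors so that every hyperedge sees at least two of them. We study how many colors an efficient algorithm needs for a $3$-uniform hypergraph on $N$ vertices that is promised to be $2$-colorable.

Krivelevich, Nathaniel, and Sudakov~\cite{KNS01} showed that $\widetilde{\cO}(N^{1/5})$ colors are enough. In the other direction, Dinur, Regev, and Smyth~\cite{DRS05} proved NP-hardness for any constant number of colors, and quasi-NP-hardness for $\cO((\log\log N)^{1/3})$ colors. Their proof combines Kneser graphs with the layered PCP of~\cite{DGKR05}. Wrochna~\cite{Wro22}, following the algebraic treatment in~\cite{BBKO21}, simplified the case of constantly many colors, again using layers. For $4$-uniform hypergraphs, whose study began with Guruswami, H{\aa}stad, and Sudan~\cite{GHS02}, Bhangale~\cite{Bha18} used Schrijver graphs to prove NP-hardness for $(\log N)^{\Omega(1)}$ colors.

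Recently, Bhangale, Krishna Priya KM, and Rubin-Toles~\cite{BKR26} reached polylogarithmic hardness in the $3$-uniform case. They rule out $\cO((\log N)^{1/4})$ colors for randomized algorithms unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{(\log n)^{\cO(1)}})$, and $\cO((\log N)^{1/8})$ colors for deterministic algorithms unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{(\log n)^{\cO(1)}})$. We give a simpler proof of both statements, in the following stronger form.

\begin{theorem}\label{thm:main}
There is a constant $\gamma>0$ such that, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{\cO(\log\log n)})$, no polynomial-time algorithm colors all $2$-colorable $3$-uniform hypergraphs on $N$ vertices, for all large $N$, with at most
\[
\gamma\left(\frac{\log N}{\log\log N}\right)^{1/3}
\]
colors. The same holds for randomized algorithms, with $\mathrm{BPTIME}$ in place of $\mathrm{DTIME}$.
\end{theorem}

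The proof uses two outside facts: the standard hardness of Label Cover and the Borsuk--Ulam theorem. Running the same reduction on a more efficient Label Cover instance gives NP-hardness. This answers the question in~\cite{BKR26} of going beyond a constant number of colors assuming only $\mathrm{P}\neq\mathrm{NP}$.

\begin{theorem}\label{thm:np}
For every constant $0<\varepsilon<1/3$, it is NP-hard to distinguish $2$-colorable $3$-uniform hypergraphs on $N$ vertices from those that cannot be colored with $(\log N)^{1/3-\varepsilon}$ colors.
\end{theorem}

\subsection{Techniques}

In the reductions of~\cite{DRS05,BKR26}, each Label Cover variable is replaced by a block of vertices indexed by sets of labels. A hyperedge consists of two disjoint sets in the block of a variable $x$, and a third set in the block of a variable $y$ to which $x$ projects. Given a coloring, one finds two disjoint sets of the same color that cover almost all labels of $x$, and decodes $x$ to the uncovered labels. There are two obstacles. First, $x$ and $y$ must be decoded with the same color; this is the purpose of the layers. Second, $y$ is decoded by a counting argument, which needs a color class that is dense among all sets of a given size. To preserve this in a small block, \cite{BKR26} sample Schrijver graphs at random. They then derandomize using almost $k$-wise independent permutations, negative association, and a moment bound.

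We avoid both obstacles by giving $y$ no block at all. The third vertex of a hyperedge lies in the block of a neighbor $x'$ of $y$. A pair of color $c$ at $x$ then yields a small set $A$ of labels of $y$ which is \emph{forbidden} for $c$: at \emph{every} neighbor of $y$, no vertex of color $c$ contains the preimage of $A$. We decode $y$ to the union of a maximal disjoint family of such sets, taking at most $2\chi$ for each color. For any neighbor $x$ of $y$, we order the labels of $x$ so that the preimages of the chosen sets become intervals. The Borsuk--Ulam theorem gives a monochromatic pair at $x$ that splits fewer than $2\chi$ of these intervals, so the quota of its color was not filled. By maximality, the lists of $x$ and $y$ are consistent. Only $\cO(\chi^3)$ labels of $y$ have to be rearranged, so the block of $x$ can simply include every ordering that might be needed.

Several ingredients come from earlier work. The form of the hyperedges, the decoding to uncovered labels, and the use of a maximal disjoint family are from~\cite{DRS05}. Excluding a color by looking for a monochromatic pair among sets that contain a forbidden set is the inductive step in~\cite{Wro22}. Joining two blocks through a common neighbor is standard for uniformity four and higher~\cite{GHS02,Bha18,ABP19}. Schrijver graphs were used to obtain small blocks in~\cite{Bha18}, and under many orderings of the labels in~\cite{BKR26}. Lemma~\ref{lem:intervals} is a variant of Schrijver's theorem, proved by the method of B\'ar\'any and Schrijver~\cite{Bar78,Sch78}. What is new is the decoding of $y$ for all colors at once, followed by the choice of an ordering adapted to it. This is what removes the layers, the counting, and the randomness.

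\medskip
\noindent{\bf Statement of AI use:} The proof and the text of this paper were produced by an AI system (Claude).

\section{Preliminaries}

We write $[R]=\{1,\dots,R\}$. Logarithms are to base $2$.

\subsection{Label Cover}

\begin{definition}[Label Cover]
An instance $\Phi$ consists of a bipartite multigraph $(X,Y,E)$, an alphabet $[R]$ with $R\ge2$, and a map $\phi_e:[R]\to[R]$ for each edge $e\in E$. A labeling $\lambda:X\cup Y\to[R]$ satisfies the edge $e=(x,y)$ if $\phi_e(\lambda(x))=\lambda(y)$. The value $\val(\Phi)$ is the largest fraction of edges satisfied by a labeling.
\end{definition}

A reduction from 3SAT to Label Cover has \emph{soundness} $\delta$ if it maps satisfiable formulas to instances of value $1$, and unsatisfiable formulas to instances of value at most $\delta$. The PCP theorem and the parallel repetition theorem give the following.

\begin{theorem}[\cite{AS98,ALMSS98,Raz98}]\label{thm:lc}
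For every integer $u\ge1$, there is a deterministic reduction from 3SAT formulas of size $n$ to Label Cover with soundness $2^{-\Omega(u)}$ and $R\le 2^{\cO(u)}$. Its running time, and hence $|E|$, is at most $n^{\cO(u)}$. The implied constants are absolute.
\end{theorem}

\subsection{Unions of Intervals}

We use the Borsuk--Ulam theorem in its Lusternik--Schnirelmann form.

\begin{theorem}[{see~\cite[Theorem 2.1.1]{Mat03}}]\label{thm:bu}
If the unit sphere of $\mathbb{R}^{\chi}$ is covered by $\chi$ open sets, then one of them contains two antipodal points.
\end{theorem}

An \emph{interval} in a finite linearly ordered set is a set of consecutive elements, possibly empty.

\begin{lemma}\label{lem:intervals}
Let $W$ be a finite linearly ordered set, and give one of $\chi$ colors to each subset of $W$ that is a union of at most $\chi$ intervals. Then two of these subsets, $S$ and $S'$, are disjoint, have the same color, and satisfy the following: among any $2\chi$ pairwise disjoint intervals, at least one is contained in $S$ or contained in $S'$. In particular, $|W\setminus(S\cup S')|<2\chi$.
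\end{lemma}

\begin{proof}
We may take $W=[R]$ with its usual order. Identify each point of the unit sphere of $\mathbb{R}^\chi$ with the real polynomial of degree less than $\chi$ that has those coefficients. Such a polynomial $q$ has fewer than $\chi$ roots, so
\[
S_q=\{a\in[R]:q(a)>0\}
\]
is a union of at most $\chi$ intervals and has a color. Let $O_q$ be the set of points $p$ of the sphere with $p(a)q(a)>0$ for all $a\in[R]$ such that $q(a)\neq0$. This set is open and contains $q$. For each color $c$, let $U_c$ be the union of the sets $O_q$ for which $S_q$ has color $c$.

By Theorem~\ref{thm:bu}, some $U_c$ contains antipodal points $p$ and $-p$. Thus $p\in O_q$ and $-p\in O_{q'}$ for some $q,q'$ such that $S=S_q$ and $S'=S_{q'}$ both have color $c$. At any $a\in[R]$ where $q$ and $q'$ are both nonzero, they have the signs of $p(a)$ and $-p(a)$, which are opposite. In particular, $S\cap S'=\emptyset$.

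Now take $2\chi$ pairwise disjoint intervals. If one is empty, it lies in $S$. Otherwise, their convex hulls in $\mathbb{R}$ are pairwise disjoint, and $qq'$ has at most $2\chi-2$ roots, so some hull contains no root. On that hull $q$ and $q'$ have constant and opposite signs, so the interval lies in $S$ or in $S'$. The last assertion follows by taking the intervals to be singletons.
\end{proof}

\section{The Reduction}\label{sec:reduction}

Fix a Label Cover instance $\Phi$ and an integer $\chi\ge2$. For an edge $e$ and a sequence $\sigma=(b_1,\dots,b_k)$ of $k\le4\chi^3$ distinct labels, the \emph{$(e,\sigma)$-order} on $[R]$ lists
\[
\phi_e^{-1}(b_1),\ \ \phi_e^{-1}(b_2),\ \ \dots,\ \ \phi_e^{-1}(b_k),\ \ \text{and then all remaining labels},
\]
each group in increasing order.

\medskip
\noindent\textbf{Vertices:} Let $V$ be the set of pairs $(x,S)$, with $x\in X$ and $S\subseteq[R]$, such that $S$ is a union of at most $\chi$ intervals in the $(e,\sigma)$-order for some edge $e$ at $x$ and some $\sigma$.

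\medskip
\noindent\textbf{Hyperedges:} Call $\big((x,S),(x,S'),(x',T)\big)\in V^3$ a \emph{test} if there are edges $e=(x,y)$ and $e'=(x',y)$, possibly equal, such that
\[
S\cap S'=\emptyset
\qquad\text{and}\qquad
\phi_{e'}^{-1}\Big(\phi_e\big([R]\setminus(S\cup S')\big)\Big)\subseteq T .
\]
A test may have repeated entries. To obtain a $3$-uniform hypergraph $H$, we take $2\chi+1$ copies of each element of $V$. Three distinct vertices of $H$ form a hyperedge if they are copies of the three entries of a test.

\medskip
There are at most $(R+1)^{4\chi^3}$ sequences $\sigma$, and each order has at most $(R+1)^{2\chi}$ unions of at most $\chi$ intervals. Hence
\begin{equation}\label{eq:size}
|V(H)|\le(2\chi+1)\,|E|\,(R+1)^{4\chi^3+2\chi}\le|E|\cdot R^{\cO(\chi^3)},
\end{equation}
and $H$ can be constructed deterministically in time polynomial in this bound.

\begin{lemma}[completeness]\label{lem:completeness}
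If $\val(\Phi)=1$, then $H$ is $2$-colorable.
\end{lemma}

\begin{proof}
Let $\lambda$ satisfy every edge. Color the copies of $(x,S)$ red if $\lambda(x)\in S$, and blue if not. In a test, $(x,S)$ and $(x,S')$ are not both red, since $S\cap S'=\emptyset$. If both are blue, then
\[
\phi_{e'}(\lambda(x'))=\lambda(y)=\phi_e(\lambda(x))\in\phi_e\big([R]\setminus(S\cup S')\big),
\]
so $\lambda(x')\in T$ and $(x',T)$ is red.
\end{proof}

\begin{lemma}[soundness]\label{lem:soundness}
If $H$ is $\chi$-colorable, then $\val(\Phi)\ge1/(8\chi^5)$.
\end{lemma}

\begin{proof}
Fix a proper $\chi$-coloring of $H$, and give each element of $V$ a color that appears on at least three of its copies. Then no test is monochromatic. We will construct lists of labels, with $|L(x)|\le2\chi^2$ for $x\in X$ and $|L(y)|\le4\chi^3$ for $y\in Y$, such that
\begin{equation}\label{eq:goal}
\phi_e(L(x))\cap L(y)\neq\emptyset\qquad\text{for every edge }e=(x,y).
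\end{equation}
This suffices: if each non-isolated variable picks a uniformly random label from its list, independently, then each edge is satisfied with probability at least $1/(8\chi^5)$.

\medskip
\noindent\emph{The lists for $X$.} Say that a color $c$ is \emph{paired at $x$} if there are $(x,S),(x,S')\in V$ of color $c$ such that $S\cap S'=\emptyset$ and $|[R]\setminus(S\cup S')|<2\chi$. In that case, fix one such pair and put $Z_{x,c}=[R]\setminus(S\cup S')$. This set is nonempty, because otherwise $\big((x,S),(x,S'),(x,S)\big)$ would be a monochromatic test. Let $L(x)$ be the union of the sets $Z_{x,c}$ over the colors paired at $x$. Then $|L(x)|\le2\chi^2$.

\medskip
\noindent\emph{The lists for $Y$.} Fix $y\in Y$. A \emph{candidate} is a pair $(e,c)$, where $e=(x,y)$ is an edge at $y$ and $c$ is paired at $x$. Its set is $A_{e,c}=\phi_e(Z_{x,c})$, which is nonempty and has fewer than $2\chi$ elements. Since no test is monochromatic, for every candidate $(e,c)$ and every edge $e'=(x',y)$,
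\begin{equation}\label{eq:forbidden}
\text{no }(x',T)\in V\text{ of color }c\text{ has }\phi_{e'}^{-1}(A_{e,c})\subseteq T.
\end{equation}
Choose an inclusion-maximal family $\mathcal{M}$ of candidates whose sets are pairwise disjoint and in which each color occurs at most $2\chi$ times. Let $L(y)$ be the union of these sets. Then $|L(y)|\le\chi\cdot2\chi\cdot2\chi=4\chi^3$.

\medskip
\noindent\emph{The lists are consistent.} Let $e=(x,y)$ be an edge, and let $\mathcal{M}$ be the family chosen for $y$. Let $\sigma$ enumerate $L(y)$, going through the sets of $\mathcal{M}$ one after another. The preimages of these sets under $\phi_e$ are pairwise disjoint intervals in the $(e,\sigma)$-order. Every union $S$ of at most $\chi$ intervals in this order has a color, namely that of $(x,S)\in V$. So Lemma~\ref{lem:intervals} applies and gives disjoint sets $S,S'$ of some color $c$. They miss fewer than $2\chi$ labels, so $c$ is paired at $x$ and $(e,c)$ is a candidate.

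The color $c$ occurs fewer than $2\chi$ times in $\mathcal{M}$. Otherwise, by Lemma~\ref{lem:intervals}, one of the $2\chi$ corresponding preimages would lie in $S$ or in $S'$, contradicting~\eqref{eq:forbidden}. Hence, if $A_{e,c}$ were disjoint from $L(y)$, we could enlarge $\mathcal{M}$ by adding $(e,c)$. Therefore $A_{e,c}$ meets $L(y)$. Since $A_{e,c}\subseteq\phi_e(L(x))$, this proves~\eqref{eq:goal}.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{thm:main}:} Given a 3SAT formula of large size $n$, set $\chi=\lceil(\log n)^{1/3}\rceil$. Apply Theorem~\ref{thm:lc} with $u=\cO(\log\log n)$ large enough that the soundness is below $1/(8\chi^5)$. Construct $H$ and add $n$ isolated vertices to it. By~\eqref{eq:size}, its number of vertices $N$ satisfies
\[
n\le N\le n+n^{\cO(u)}2^{\cO(u\chi^3)}\le n^{K\log\log n}
\]
for an absolute constant $K$, and the construction takes time $n^{\cO(\log\log n)}$. It follows that $\log N/\log\log N\le K\log n\le K\chi^3$. With $\gamma=K^{-1/3}$, an algorithm as in the theorem therefore uses at most $\chi$ colors on $H$ whenever $H$ is $2$-colorable.

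Run the algorithm on $H$ for its allotted time, and accept if it returns a proper coloring with at most $\chi$ colors. By Lemma~\ref{lem:completeness}, satisfiable formulas are accepted (with probability at least $2/3$ if the algorithm is randomized). By Lemma~\ref{lem:soundness}, unsatisfiable formulas are never accepted. This decides 3SAT in deterministic, respectively randomized, time $n^{\cO(\log\log n)}$.\qed

\section{NP-Hardness}

The size bound~\eqref{eq:size} is linear in $|E|$, so a Label Cover instance of polynomial size can give a polynomial-time reduction. As in~\cite{Bha18}, we start from the PCP of Moshkovitz and Raz. We reduce its soundness by a constant number of repetitions, following Dinur and Steurer. These two results are not needed for Theorem~\ref{thm:main}.

\begin{theorem}[\cite{MR10}]\label{thm:mr}
There is a constant $C$ such that, for every $\rho=\rho(n)\in(0,1/2]$, there is a deterministic reduction from 3SAT formulas of size $n$ to Label Cover with soundness $\rho$, $|E|\le(n/\rho)^{C}$, and $\log R\le\rho^{-C}$. It runs in time polynomial in $n$, $1/\rho$, and $R$.
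\end{theorem}

The $k$-fold parallel repetition $\Phi^{\otimes k}$ has edge set $E^k$ and alphabet $[R]^k$, with the maps applied coordinatewise. It has value $1$ if $\Phi$ does.

\begin{theorem}[\cite{DS14}]\label{thm:ds}
If $\val(\Phi)\le\rho$, then $\val(\Phi^{\otimes k})\le(4\rho)^{k/4}$.
\end{theorem}

\noindent{\bf Proof of Theorem~\ref{thm:np}:} Given a 3SAT formula of large size $n$, set
\[
\chi=\big\lceil(\log n)^{1/(3+\varepsilon)}\big\rceil,\qquad
k=\lceil20C/\varepsilon\rceil,\qquad
\rho=\tfrac14\,(9\chi^5)^{-4/k}.
\]
Apply Theorem~\ref{thm:mr} and take the $k$-fold repetition. By Theorem~\ref{thm:ds}, the soundness is at most $1/(9\chi^5)$. Since $k$ is a constant, the repeated instance has $|E|=n^{\cO(1)}$ and
\[
\log R\le k\rho^{-C}=\cO(\chi^{20C/k})=\cO(\chi^{\varepsilon}).
\]
Thus $R^{\chi^3}=2^{\cO(\chi^{3+\varepsilon})}=n^{\cO(1)}$. By~\eqref{eq:size}, the hypergraph $H$ of Section~\ref{sec:reduction} has $N=n^{\cO(1)}$ vertices and is built in polynomial time. By Lemmas~\ref{lem:completeness} and~\ref{lem:soundness}, it is $2$-colorable if the formula is satisfiable, and is not $\chi$-colorable otherwise. Finally, $1/(3+\varepsilon)>1/3-\varepsilon$, so $\chi\ge(\log N)^{1/3-\varepsilon}$ for large $n$.\qed

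\begin{thebibliography}{ALMSS98}

\bibitem[ABP19]{ABP19}
Per Austrin, Amey Bhangale, and Aditya Potukuchi.
\newblock Simplified inapproximability of hypergraph coloring via $t$-agreeing families.
\newblock arXiv:1904.01163, 2019.

\bibitem[ALMSS98]{ALMSS98}
Sanjeev Arora, Carsten Lund, Rajeev Motwani, Madhu Sudan, and Mario Szegedy.
\newblock Proof verification and the hardness of approximation problems.
\newblock {\em Journal of the ACM}, 45(3):501--555, 1998.

\bibitem[AS98]{AS98}
Sanjeev Arora and Shmuel Safra.
\newblock Probabilistic checking of proofs: A new characterization of NP.
\newblock {\em Journal of the ACM}, 45(1):70--122, 1998.

\bibitem[B\'ar78]{Bar78}
Imre B\'ar\'any.
\newblock A short proof of Kneser's conjecture.
\newblock {\em Journal of Combinatorial Theory, Series A}, 25(3):325--326, 1978.

\bibitem[BBKO21]{BBKO21}
Libor Barto, Jakub Bul\'{\i}n, Andrei Krokhin, and Jakub Opr\v{s}al.
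\newblock Algebraic approach to promise constraint satisfaction.
\newblock {\em Journal of the ACM}, 68(4):28:1--28:66, 2021.

\bibitem[Bha18]{Bha18}
Amey Bhangale.
\newblock NP-hardness of coloring 2-colorable hypergraph with poly-logarithmically many colors.
\newblock In {\em ICALP 2018}, LIPIcs 107, pages 15:1--15:11, 2018.

\bibitem[BKR26]{BKR26}
Amey Bhangale, Krishna Priya KM, and Simon Rubin-Toles.
\newblock Hardness of coloring 2-colorable 3-uniform hypergraphs with $\log^{\Omega(1)}n$ colors.
\newblock arXiv:2610.37869, 2026.

\bibitem[DGKR05]{DGKR05}
Irit Dinur, Venkatesan Guruswami, Subhash Khot, and Oded Regev.
\newblock A new multilayered PCP and the hardness of hypergraph vertex cover.
\newblock {\em SIAM Journal on Computing}, 34(5):1129--1146, 2005.

\bibitem[DRS05]{DRS05}
Irit Dinur, Oded Regev, and Clifford Smyth.
\newblock The hardness of 3-uniform hypergraph coloring.
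\newblock {\em Combinatorica}, 25(5):519--535, 2005.

\bibitem[DS14]{DS14}
Irit Dinur and David Steurer.
\newblock Analytical approach to parallel repetition.
\newblock In {\em STOC 2014}, pages 624--633, 2014. arXiv:1305.1979.

\bibitem[GHS02]{GHS02}
Venkatesan Guruswami, Johan H{\aa}stad, and Madhu Sudan.
\newblock Hardness of approximate hypergraph coloring.
\newblock {\em SIAM Journal on Computing}, 31(6):1663--1686, 2002.

\bibitem[KNS01]{KNS01}
Michael Krivelevich, Ram Nathaniel, and Benny Sudakov.
\newblock Approximating coloring and maximum independent sets in 3-uniform hypergraphs.
\newblock {\em Journal of Algorithms}, 41(1):99--113, 2001.

\bibitem[Mat03]{Mat03}
Ji\v{r}\'{\i} Matou\v{s}ek.
\newblock {\em Using the Borsuk--Ulam Theorem}.
\newblock Springer, 2003.

\bibitem[MR10]{MR10}
Dana Moshkovitz and Ran Raz.
\newblock Two-query PCP with subconstant error.
\newblock {\em Journal of the ACM}, 57(5), Article 29, 2010.

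\bibitem[Raz98]{Raz98}
Ran Raz.
\newblock A parallel repetition theorem.
\newblock {\em SIAM Journal on Computing}, 27(3):763--803, 1998.

\bibitem[Sch78]{Sch78}
Alexander Schrijver.
\newblock Vertex-critical subgraphs of Kneser graphs.
\newblock {\em Nieuw Archief voor Wiskunde}, 26(3):454--461, 1978.

\bibitem[Wro22]{Wro22}
Marcin Wrochna.
\newblock A note on hardness of promise hypergraph colouring.
\newblock arXiv:2205.14719, 2022.

\end{thebibliography}

\end{document}
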